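# Lagrange's theorem for finite flat group schemes in the case $e\leq p-1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grothendieck asked whether every finite locally free group scheme is killed by its order. This holds over reduced bases, for commutative groups (Deligne), and over Artin local rings satisfying $\mathfrak m^p=p\mathfrak m=0$ (Schoof), but not in general.

We prove that it holds over every quotient of a discrete valuation ring of mixed characteristic $(0,p)$ with absolute ramification index at most $p-1$. There is no condition on the group, on the length of the ring or on $p$. In particular, the answer is positive over $\mathbb Z/N\mathbb Z$ for every $N$.

**Contents.** 1. Introduction. 2. The objects under study. 3. Points congruent modulo $\pi$. 4. Study of the special fibre. 5. Annihilation by the order. 6. Consequences.

## 1. Introduction

We fix a prime $p$ and an algebraically closed field $k$ of characteristic $p$. Let $\mathcal O$ be a complete discrete valuation ring of characteristic zero with residue field $k$. We choose a uniformizer $\pi$ and write $e$ for the absolute ramification index, so that $p\mathcal O=\pi^e\mathcal O$. We also fix $m\geq1$ and put $R=\mathcal O/\pi^m$.

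By a *group* over a ring we mean a finite locally free group scheme, not assumed commutative. Its *order* is the rank of its algebra. It is *killed by* an integer $M$ if $g^M=1$ for all its points $g$, with values in any algebra. The special fibre of a group $G$ is denoted by $G_k$. Our main result is the following.

**Theorem 1.0.1.** *Suppose $e\leq p-1$. Then every group over $R$ is killed by its order.*

Whether a group is always killed by its order is a question of Grothendieck ([SGA3, VIII, 7.3.1]; see also [Sch19]). The answer is positive over a reduced base ([SGA3, VII$_A$, 8.5]) and, by a theorem of Deligne, for commutative groups ([TO70, §1]). Schoof [Sch01] treated the Artin local rings with $\mathfrak m^p=p\mathfrak m=0$. Among our rings $R$, these are the ones with $m\leq e+1$, which include $\mathbb Z/p^2$ but not $\mathbb Z/p^3$. Schoof and Torti [Tor25] also treated, over any Artin base, the special fibres $\alpha_p\rtimes\mu_{p^t}$ with nontrivial action. Those deform only in characteristic $p$.

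Some hypothesis on the base is needed. In 2026 A. Mathew made public a counterexample of order $4$ over $\mathbb Z[a,b]/(a^3,b^3,a^2b+2)$. (We have no printed reference for it and do not use it.) Theorem 1.0.1 allows any $m$ and any special fibre. It does not address $e\geq p$, nor rings whose maximal ideal is not principal.

Section 2 sets up the objects and bounds the cotangent space of a homogeneous space. In section 3 we compare points that are congruent modulo $\pi$, and obtain a bound independent of $m$:

**Theorem 1.0.2.** *Suppose $e\leq p-1$. Let $G$ be a connected group over $R$ such that $G_k$ is killed by $p^b$. Then the cotangent module $\omega_G$ of $G$ at the origin is killed by $p^b$, and $G$ is killed by $p^{2b}$.*

The same computation gives a lifting criterion:

**Theorem 1.0.3.** *Suppose $e\leq p-1$. A connected group over $k$ killed by $p^b$ lifts to $\mathcal O$ if and only if it lifts to $\mathcal O/\pi^{eb+1}$.*

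Theorem 1.0.2 settles the question when the exponent of $G_k$ is at most the square root of its order. Section 4 shows that this nearly holds for unipotent groups, and measures how diagonalizable subgroups can make it fail. In section 5 we see that such a subgroup either allows a dévissage or forces $m$ to be small, and we deduce Theorem 1.0.1.

Section 6 passes to other bases and gives in particular:

**Theorem 1.0.4.** *For every $N\geq 1$, every group over $\mathbb Z/N\mathbb Z$, or over a smooth $\mathbb Z/N\mathbb Z$-algebra, is killed by its order.*

It ends with examples showing that the bounds of Theorems 1.0.2 and 1.0.3 cannot be lowered in general.

## 2. The objects under study

From now on $e\leq p-1$. In particular $p^i\geq1+ie$ for all $i\geq0$, and $\pi^i/i!\in\pi\mathcal O$ for all $i\geq1$.

### 2.1. Connected groups

If $H$ is a closed flat subgroup of a group $G$, then $G/H$ is a finite flat scheme and $G\to G/H$ is an $H$-torsor. If $H$ is normal, and $H$ and $G/H$ are killed by $M$ and $M'$, then $G$ is killed by $MM'$. By the connected-étale sequence, it is therefore enough to prove Theorem 1.0.1 for connected groups.

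We use the following standard facts about a connected group $\Gamma$ over $k$. For (F1), see [Wat79, 14.4]. For (F2) and (F3), see [SGA3, XVII] or [DG70, IV].

**(F1)** The algebra of $\Gamma$ is $k[x_1,\dots,x_r]/(x_1^{p^{h_1}},\dots,x_r^{p^{h_r}})$ with $h_1\geq\dots\geq h_r\geq1$. The order is $p^n$, where $n=\sum h_i$. We write $r=r(\Gamma)$ and call $h_1$ the *height*. The Frobenius kernel $\Gamma[F^j]$ is defined by the equations $x_i^{p^j}=0$. The quotient $\Gamma/\Gamma[F^j]$ corresponds to the subalgebra generated by the $x_i^{p^j}$, and it embeds in $\Gamma^{(p^j)}$.

**(F2)** The group $\Gamma$ is unipotent if and only if it contains no $\mu_p$. In that case every chain of normal subgroups refines to a central series with quotients $\alpha_p$.

**(F3)** If $\Gamma$ is an iterated extension of copies of $\mu_p$, it is diagonalizable. If $\Gamma$ has a unipotent normal subgroup with diagonalizable quotient, this extension splits.

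Until the end of section 5, $G=\operatorname{Spec}A$ is a connected group over $R$ with augmentation ideal $I$. Outside section 4, the integers $n,r,h_i$ are those of $G_k$.

### 2.2. The ideal of a point

For an $R$-algebra $B$ and $g\in G(B)$, put $\mathfrak a(g)=g(I)B$. Thus $g\equiv1$ modulo an ideal if and only if that ideal contains $\mathfrak a(g)$.

In the convolution algebra $\operatorname{Hom}_R(A,B)$ we have $g=1+\xi$, where $\xi$ takes values in $\mathfrak a(g)$. The binomial formula gives the classical estimate (compare [Sch01])
$$\mathfrak a(g^{p^l})\subset\sum_{i=0}^l p^{l-i}\,\mathfrak a(g)^{p^i}.\tag{1}$$

**Lemma 2.2.1.** *Let $g\in G(B)$.*

*i) If $g\equiv1\pmod{\pi^s}$ with $s\geq1$, then $g^{p^l}\equiv1\pmod{\pi^{s+el}}$.*

*ii) Suppose that $r\geq2$, that $g$ lies in $G_k[F^j]$ modulo $\pi$, and that $el\geq m+r-2$. Then $g^{p^{j+l}}=1$.*

**Proof.** Part i) follows from (1), because $e(l-i)+sp^i\geq el+s$.

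For ii), the ideal $\mathfrak a(g)$ has $r$ generators whose $p^j$-th powers lie in $\pi B$. If $d_1+\dots+d_r=p^{j+i}$, then $\sum\lfloor d_\nu/p^j\rfloor\geq p^i-r+1$. Hence, for $0\leq i\leq l$, the ideal $p^{l-i}\mathfrak a(g)^{p^{j+i}}$ is divisible by $\pi$ to the power
$$e(l-i)+p^i-r+1\geq el-r+2\geq m.$$
The other terms of (1), written for $p^{j+l}$, are divisible by $p^l$, which is zero in $R$. ∎

### 2.3. The module $\omega_X$

Let $H\subset G$ be a closed flat subgroup and let $X=G/H=\operatorname{Spec}C$. Write the cotangent module of $X$ at the origin as
$$\omega_X\simeq\bigoplus_{i=1}^sR/\pi^{a_i},\qquad 1\leq a_i\leq m,$$
and put $\Pi=\operatorname{diag}(\pi^{a_1},\dots,\pi^{a_s})$.

The *free rank* of a finite $R$-module $M$ is $\dim_k\pi^{m-1}M$. It cannot increase on passing to a quotient. For $\omega_X$, it is the number of $a_i$ equal to $m$.

Let $P=\mathcal O[[x_1,\dots,x_s]]$ and $\mathfrak n=(x_1,\dots,x_s)$.

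**Lemma 2.3.1.** *There are $f_1,\dots,f_s\in\mathfrak n$ and a basis $\partial_1,\dots,\partial_s$ of the continuous $\mathcal O$-derivations of $P$ such that $\widetilde C=P/(f)$ is finite and free over $\mathcal O$, $\widetilde C/\pi^m\simeq C$ as augmented algebras, and*
$$(\partial_jf_i)_{i,j}\equiv\Pi\pmod{(\pi^m,f)}.$$
*If all $a_i<m$, the congruence can be arranged to hold modulo $(f)$.*

**Proof.** The complete intersection $A/\pi$ is flat over $C/\pi$, so $C/\pi$ is a complete intersection [Avr75]. Choose a surjection $P\to C$ sending the $x_i$ into the augmentation ideal. The kernel of $k[[x]]\to C/\pi$ is generated by a regular sequence of length $s$. Since $C$ is flat over $R$, this sequence lifts to elements $f_i\in\mathfrak n$ with $C=P/(\pi^m,f)$. As $(\pi,f)$ is a regular sequence, $P/(f)$ is finite and free over $\mathcal O$.

The sheaf $\Omega_{X/R}$ is $G$-equivariant, so $A\otimes_C\Omega_{C/R}\simeq A\otimes_R\omega_X$. Now $A$ is finite and free over the Artin local ring $C$. The Krull–Schmidt theorem therefore gives $\Omega_{C/R}\simeq C\otimes_R\omega_X$.

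Thus the Jacobian matrix and $\Pi$ are two $s\times s$ presentations of one module over the local ring $C$. They differ by invertible matrices on the left and on the right. Lift these matrices to $P$, and apply them to the $f_i$ and to the $\partial/\partial x_j$ respectively. This gives the congruence.

If all $a_i<m$, it reads $(\partial_jf_i)\equiv\Pi(1+\pi W)\pmod{(f)}$ for some matrix $W$. We then change the derivations by $(1+\pi W)^{-1}$. ∎

**Proposition 2.3.2.** *If $X$ has rank $p^d$, then $a_1+\dots+a_s\leq ed$.*

**Proof.** In $\widetilde C$, the $i$-th row of $(\partial_jf_i)$ is divisible by $\pi^{a_i}$. So the Jacobian determinant $\mathrm{Jac}(f)$ lies in $\pi^{\sum a_i}\widetilde C$. By Tate's formula ([MR70, Appendix], [dSRS97, §2]), there is a linear form $\lambda:\widetilde C\to\mathcal O$ such that $\operatorname{Tr}(c)=\lambda(c\,\mathrm{Jac}(f))$ for all $c\in\widetilde C$. Take $c=1$. ∎

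## 3. Points congruent modulo $\pi$

### 3.1. A differential system

We apply Lemma 2.3.1 with $X=G$, so that $s=r$, and regard $f$ as a column vector.

Let $B$ be a complete noetherian local $\mathcal O$-algebra of residue characteristic $p$, and let $\mathfrak b$ be a proper ideal of $B$. Let $\varphi:P\to B$ be a continuous homomorphism of $\mathcal O$-algebras with $\varphi(\mathfrak n)\subset\mathfrak b$. We assume either that $\pi^mB=0$, or that the congruence of Lemma 2.3.1 holds modulo $(f)$.

**Lemma 3.1.1.** *There are homomorphisms $\varphi_w:P\to B$, indexed by $w\in\mathfrak b^{\oplus r}$, with the following properties.*

*i) The $\varphi_w$ are exactly the continuous homomorphisms $\psi$ with $\psi(x_i)\equiv\varphi(x_i)\pmod{\pi\mathfrak b}$ for all $i$. Moreover $\varphi_w(x_i)-\varphi(x_i)\in(\pi w_1,\dots,\pi w_r)$.*

*ii) There are $r\times r$ matrices $\alpha,\beta$ of power series over $B$ without constant term such that*
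$$\varphi_w(f)=(1+\beta(w))\,\varphi(f)+\pi\,(1+\alpha(w))\,\Pi w.$$

**Proof.** If $\pi^mB=0$, we compute modulo $\pi^m$ throughout. Regard the $w_j$ first as indeterminates. Let $D=\sum w_j\partial_j$ act on $P[[w]]$, with $Dw_j=0$. The series
$$\exp(\pi D)=\sum_{i\geq0}\frac{\pi^i}{i!}D^i$$
converges because $D$ raises the degree in $w$, and it is a ring homomorphism. Define $\varphi_w$ by applying $\exp(\pi D)$, then $\varphi$, then evaluation at $w$.

Since $\pi^i/i!\in\pi\mathcal O$ for $i\geq1$, we have $\varphi_w(x)=\varphi(x)+\pi\Theta(w)$. Here $\Theta$ is a system of power series without constant term, whose linear part $(\varphi(\partial_jx_i))$ is invertible. It has a formal inverse, so it permutes $\mathfrak b^{\oplus r}$. This proves i).

By Lemma 2.3.1, $Df=\Pi w+Lf$ for a matrix $L$ which is linear in $w$. Since $D(\Pi w)=0$, induction gives $D^if=\alpha_i\Pi w+\beta_if$, where
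$$\alpha_1=1,\quad\beta_1=L,\quad\alpha_{i+1}=D\alpha_i+\beta_i,\quad\beta_{i+1}=D\beta_i+\beta_iL.$$
The matrices $\alpha_i$ and $\beta_i$ are homogeneous in $w$, of degrees $i-1$ and $i$. Multiplying by $\pi^i/i!$ and summing gives ii). ∎

### 3.2. Bounding the exponent

Take $B=R[[x_1,\dots,x_r]]$. We again write $\mathfrak n$ for its augmentation ideal, and put $J=(f)$, so that $A=B/J$. As $f$ is a regular sequence, $J/\mathfrak nJ$ is free over $R$ on the $f_i$. Put
$$\mathcal H(A)=(J\cap\mathfrak n^2)/\mathfrak nJ.$$
The congruence of Lemma 2.3.1, evaluated at the origin, shows that $\pi^{m-a_i}f_i$ defines an element of $\mathcal H(A)$.

**Lemma 3.2.1.** *The map $g\mapsto g^M$ acts on $\mathcal H(A)$ as multiplication by $M$.*

**Proof.** A homomorphism of augmented algebras lifts to their presentations. Two lifts agree modulo $J$, so on $\mathfrak n^2$ they agree modulo $\mathfrak nJ$. Hence $\mathcal H$ is a functor.

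Present $A\otimes A$ by the equations $f(x),f(x')$. We see that the two projections $G\times G\to G$ induce an isomorphism $\mathcal H(A)^{\oplus2}\to\mathcal H(A\otimes A)$. Its inverse is induced by the two inclusions $G\to G\times G$. So the group law induces the diagonal map, and the diagonal of $G$ induces the sum. The product of two maps $G\to G$ fixing the origin therefore acts by the sum of their actions. ∎

**Proof of Theorem 1.0.2.** Let $h:A\to A$ correspond to $g\mapsto g^{p^b}$. By hypothesis $h(I)\subset I\cap\pi A=\pi I$. So $h$ lifts to an endomorphism $\tilde h$ of $B$ with $\tilde h(x_i)\in\pi\mathfrak n$.

Apply Lemma 3.1.1 with $\mathfrak b=\mathfrak n$ and $\varphi(x_i)=0$. We get $\tilde h=\varphi_w$ for some $w\in\mathfrak n^{\oplus r}$, and
$$\tilde h(f)=\pi(1+\alpha(w))\Pi w.$$
The left side has entries in $J$, and $\alpha(w)$ has entries in $\mathfrak n$. Consequently
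$$\pi^{1+a_i}w_i\in J\qquad\text{and}\qquad\tilde h(f_i)\equiv\pi^{1+a_i}w_i\pmod{\mathfrak nJ}.\tag{2}$$

It follows that $h$ kills the class of $\pi^{m-a_i}f_i$ in $\mathcal H(A)$. By Lemma 3.2.1, $p^b\pi^{m-a_i}=0$ in $R$. Thus $a_i\leq eb$, which is the first assertion.

Now (2) gives $p^b\pi w_i\in J$, so $p^bh(I)=0$ by Lemma 3.1.1 i). Let $g\in G(A)$ be the universal point. Since $A$ is free over $R$, we obtain $g^{p^b}\equiv1$ modulo $\pi^{\max(1,\,m-eb)}$. Lemma 2.2.1 i) then gives $g^{p^{2b}}=1$. ∎

### 3.3. A Hensel-type lemma

The argument below is a variant of Fontaine's [Fon85, Proposition 1.7]. We allow unequal $a_i$, and we keep track of origins in order to include $e=p-1$.

**Proposition 3.3.1.** *If $\omega_G$ has free rank zero, then $G_k$ lifts to a group over $\mathcal O$.*

**Proof.** Choose $f$ and $\partial$ as in the last assertion of Lemma 2.3.1, and put $\widetilde A=P/(f)$. Let $B$ be a tensor power of $\widetilde A$ over $\mathcal O$, with augmentation ideal $\mathfrak b$. All homomorphisms below respect augmentations.

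First, two homomorphisms $\widetilde A\to B$ that agree modulo $\pi$ are equal. Indeed they have the form $\varphi$ and $\varphi_w$. Lemma 3.1.1 ii) gives $\pi\Pi w=0$, hence $w=0$.

Next, every homomorphism $A\to B/\pi^m$ agrees modulo $\pi$ with a homomorphism $\widetilde A\to B$. To see this, lift it to $\varphi:P\to B$. Then $\varphi(f)=\pi^mu$ with $u\in\mathfrak b^{\oplus r}$, and the equation $\varphi_w(f)=0$ becomes
$$w=-\pi^{m-1}\Pi^{-1}\,(1+\alpha(w))^{-1}(1+\beta(w))\,u.$$
The matrix $\pi^{m-1}\Pi^{-1}$ is integral and $u$ has entries in $\mathfrak b$. So the right side is a $\mathfrak b$-adic contraction of $\mathfrak b^{\oplus r}$, and it has a fixed point.

The comultiplication and the antipode of $G_k$ therefore lift to $\widetilde A$. The group axioms hold modulo $\pi$, so they hold by the first step. ∎

**Proof of Theorem 1.0.3.** For a lift $G$ with $m=eb+1$, Theorem 1.0.2 shows that $\omega_G$ has free rank zero. Proposition 3.3.1 applies. The converse is clear. ∎

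**Corollary 3.3.2.** *Suppose that $e=1$, that $G_k$ is unipotent, and that $\omega_G$ has free rank zero. Then $G_k$ is killed by $p^{\lfloor n/2\rfloor}$.*

**Proof.** Let $\widetilde G$ be a lift of $G_k$ to $\mathcal O$. Its geometric generic fibre is a finite $p$-group, whose Frattini series is Galois stable. Taking schematic closures as in [Ray74, §2], we write $\widetilde G$ as an iterated extension of nontrivial groups killed by $p$.

Their special fibres are connected and unipotent. None has order $p$, because $\alpha_p$ does not lift to $\mathcal O$ when $e=1$ [TO70]. So there are at most $n/2$ of them. ∎

## 4. Study of the special fibre

In this section all finite groups are connected and defined over $k$.

### 4.1. Unipotent groups

**Lemma 4.1.1.** *A unipotent group $U$ of order $p^n$ is killed by $p^{\lceil n/2\rceil}$. If $p$ is odd and $r(U)\geq2$, it is killed by $p^{\lfloor n/2\rfloor}$.*

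**Proof.** Suppose first that $n=2$. Then $U$ is a central extension of $\alpha_p$ by $\alpha_p$, so it embeds in a central extension of $\alpha_p$ by $\mathbb G_a$. The latter are classified by
$$H^2(\alpha_p,k)=\operatorname{Ext}^2_{k[\xi]/\xi^p}(k,k).$$
This is a line, spanned by the class of the subgroup $\{(x,y):x^p=0\}$ of the Witt vectors of length two. On that subgroup $p(x,y)=(0,x^p)=0$. Hence $U$ is commutative and killed by $p$. The first assertion follows by (F2).

For the second, we treat $n=3$ next. There is a central $\alpha_p$ with commutative quotient, so all commutators lie in this $\alpha_p$. Baer's formula
$$g*g'=gg'\,[g',g]^{(p+1)/2},\qquad [g',g]=g'^{-1}g^{-1}g'g,$$
defines a commutative group law on the scheme $U$ with the same power maps. The new group is still an iterated extension of copies of $\alpha_p$. The image of its Frobenius has order $p^{3-r(U)}\leq p$, so the Verschiebung kills it. Thus $p=VF=0$.

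For $n\geq4$, refine the chain $1\subset U[F]\subset U$ as in (F2), and let $U'$ be the term of index $p^2$. Then $r(U')=\min(r(U),n-2)\geq2$, and we conclude by induction. ∎

### 4.2. Semi-direct products

Let $\Gamma=U\rtimes\mu_{p^t}$ have order $p^n$, with $U$ unipotent and $t\geq0$.

**Lemma 4.2.1.** *Suppose that the height of $\Gamma$ is greater than $t$. Then $\Gamma$ is killed by $p^{\lceil n/2\rceil}$. If moreover $p$ is odd and $r(U)\geq2$, it is killed by $p^{\lfloor n/2\rfloor}$.*

**Proof.** We use induction on $t$. The case $t=0$ is Lemma 4.1.1.

Let $t\geq1$ and $r=r(\Gamma)=r(U)+1$. The quotient $\Gamma/\Gamma[F]=(U/U[F])\rtimes\mu_{p^{t-1}}$ has order $p^{n-r}$ and height greater than $t-1$. So it is killed by $p^b$, where $b=\lceil(n-r)/2\rceil$.

The group $U/U[F]$ has order at least $p^t$. Hence $n-r\geq2t-1$ and $b\geq t$. Every $p^b$-th power in $\Gamma$ therefore lies in $\Gamma[F]\cap U=U[F]$, a group of order $p^{r-1}$. Apply Lemma 4.1.1 to $U[F]$, and observe that
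$$b+\left\lceil\frac{r-1}2\right\rceil\leq\frac{n+1}2,\qquad b+\left\lfloor\frac{r-1}2\right\rfloor\leq\frac n2.$$
Both assertions follow. ∎

**Lemma 4.2.2.** *Suppose that $t\geq1$, that $r(U)=1$, and that $\mu_p$ acts nontrivially on $U$. Put $q=p^t$ and let $\lambda:\Gamma\to\mu_q$ be the projection. Then every point $g$ of $\Gamma$ satisfies $g^q\equiv1$ modulo $(\lambda(g)-1)^{q-1}$.*

**Proof.** Choose a coordinate $v$ on $U$ which is homogeneous under $\mu_p$. Its weight is nonzero.

We show by induction that $U_i=U[F^i]$ is commutative and killed by $p$. This is true for $U_1=\alpha_p$, which is central by (F2). If it is true for $U_i$, it is true for $U_{i+1}/U_1\subset U_i^{(p)}$. The commutator map and the $p$-th power map of $U_{i+1}$ then take values in $U_1$ and factor through $U_{i+1}/U_1$. The algebra $k[v^p]$ of this quotient has weight zero. Both maps are $\mu_p$-equivariant, so both pull $v$ back to $0$.

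Now let $\zeta=1+y$ be the universal point of $\mu_q$, and let $\sigma$ be conjugation by $\zeta$ on $U$, over $k[y]/y^q$. The endomorphism ring of $U$ has characteristic $p$. Hence
$$(u\zeta)^q=(1+\sigma+\dots+\sigma^{q-1})(u)=(\sigma-1)^{q-1}(u).$$
The endomorphism $\sigma-1$ is trivial modulo $y$, so it pulls $v$ back to a multiple of $yv$. Its $(q-1)$-th iterate is thus trivial modulo $y^{q-1}$. ∎

### 4.3. The top quotient

**Lemma 4.3.1.** *Let $\Gamma$ be a group with $r(\Gamma)\geq2$, and let $t$ be the largest integer such that $\Gamma$ contains $\mu_{p^t}$. If $t\geq1$, then $\Gamma/\Gamma[F^{h_2}]$ is killed by $p^b$ for some $b$ with $2b\leq h_1-h_2+t$.*

**Proof.** This quotient $Q$ has order $p^d$, where $d=h_1-h_2$, and $r(Q)\leq1$. If $Q$ is unipotent, take $b=\lceil d/2\rceil$.

Otherwise $Q[F]=\mu_p$. Each $Q[F^{i+1}]/Q[F^i]$ embeds in a Frobenius twist of $Q[F]$, so $Q\simeq\mu_{p^d}$ by (F3). Since $Q$ embeds in a Frobenius twist of $\Gamma$ and $k$ is perfect, $d\leq t$. Take $b=d$. ∎

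## 5. Annihilation by the order

### 5.1. The case $r=1$

This case uses no hypothesis on the ramification. The description of exterior powers in the proof is that of Laksov and Thorup [LT09].

**Lemma 5.1.1.** *If $r=1$, then $G$ is killed by its order.*

**Proof.** Here $G$ is a closed subscheme of the affine line. Let $B$ be an $R$-algebra and $g\in G(B)$. Let $Z=\operatorname{Spec}C\subset G_B$ be defined by a monic polynomial $\Phi$ of degree $d\geq1$, and suppose that $gZ=Z$. We prove by induction on $d$ that $g^d=1$. The case $Z=G_B$ is the lemma.

Let $\sigma$ be the automorphism of $C$ induced by $g$, and put $c_j=\operatorname{Tr}(\wedge^j\sigma)$. Fix $0<j<d$.

The finite locally free closed subschemes of $Z$ of degree $j$ correspond to the monic factors of $\Phi$ of degree $j$. They are represented by a $B$-algebra $S$, which is locally free of rank $\binom dj$ and generated by the coefficients of the universal factor. Let $\mathcal Q$ be the universal quotient of $C\otimes_BS$.

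The natural map $\wedge^j_BC\to\wedge^j_S\mathcal Q$ sends $x^{n_1}\wedge\dots\wedge x^{n_j}$, for $n_1<\dots<n_j$, to the corresponding Schur polynomial in the roots of the universal factor, times $1\wedge x\wedge\dots\wedge x^{j-1}$. Schur polynomials span the symmetric polynomials. So this map is surjective, and it is bijective by equality of ranks. It makes $\wedge^jC$ an $S$-module on which $\tau=\wedge^j\sigma$ is semilinear for the induced automorphism $\sigma$ of $S$.

For $a,a'\in S$, the traces over $B$ satisfy
$$\operatorname{Tr}\big(a'(\sigma(a)-a)\tau\big)=\operatorname{Tr}(a'\tau a)-\operatorname{Tr}(aa'\tau)=0.$$
The linear form $a\mapsto\operatorname{Tr}(a\tau)$ thus vanishes on the ideal $\mathfrak f$ generated by the elements $\sigma(a)-a$. Over $S/\mathfrak f$ the universal subscheme is stable under $g$, so $g^j=1$ there by induction. Therefore $\mathfrak a(g^j)S\subset\mathfrak f$, and $\mathfrak a(g^j)c_j=0$. In particular $c_j\sigma^{-j}=c_j$.

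The Cayley–Hamilton identity $\sum_{j=0}^d(-1)^jc_j\sigma^{-j}=0$ now shows that $c_d\sigma^{-d}$ is a scalar. Since $c_d$ is a unit and $\sigma(1)=1$, we get $\sigma^d=1$. As $Z$ is faithfully flat over $B$, this gives $g^d=1$. ∎

### 5.2. Diagonalizable subgroups

The algebra $A$ is a finite flat complete intersection, so it is isomorphic to its $R$-dual as an $A$-module. Hence $\operatorname{Ann}_A(I)$ is free of rank one over $R$, and its formation commutes with base change. Conjugation acts on it through a character $\Delta:G\to\mathbb G_m$. Let $\delta\in\omega_G$ be the class of $\Delta-1$, and put $\omega'_G=\omega_G/R\delta$.

Call a group $G'$ over $R$ a *twist* of $G$ if $G'_k=G_k$ and the two groups become isomorphic over a finite faithfully flat $R$-algebra. Twisting does not change the integers that kill the group, the character $\Delta_k$, or the free ranks of $\omega_G$ and $\omega'_G$.

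**Lemma 5.2.1.** *Every diagonalizable subgroup $T_k\subset G_k$ lifts to a diagonalizable subgroup of a twist of $G$.*

**Proof.** Embed $G$ in some $\mathrm{GL}_d$. The quotient $Y=\mathrm{GL}_d/G$ is affine and smooth over $R$. By lifting the weight decomposition of $k^d$, we lift $T_k$ to a diagonalizable subgroup $T\subset\mathrm{GL}_d$.

The fixed scheme $Y^T$ is smooth ([CGP15, A.8.10]). The origin of $Y_k$ therefore lifts to a point $y\in Y^T(R)$. The stabilizer $G'$ of $y$ contains $T$ and has special fibre $G_k$. It becomes conjugate to $G$ over the fibre of $\mathrm{GL}_d\to Y$ at $y$, which is a $G$-torsor. ∎

**Lemma 5.2.2.** *Let $\mu_p\subset G$ act by conjugation, with weights $\chi_1,\dots,\chi_r\in\mathbb Z/p$ on $\omega_G\otimes k$.*

*i) The part of $\omega_G$ of nonzero weight is free over $R$.*

*ii) The subgroup $\mu_p$ is central in $G$ if and only if all $\chi_i$ vanish, if and only if it is central in $G_k$.*

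*iii) The restriction of $\Delta$ to $\mu_p$ has weight $-\sum\chi_i$.*

**Proof.** Choose homogeneous generators $y_1,\dots,y_r$ of $I$, of weights $\chi_i$. They generate the algebra $A$, which proves ii).

Write $A=R[[y]]/J$. The ideal $J$ is homogeneous. Any two minimal presentations of $A/\pi$ differ by an automorphism of $k[[y]]$, so by (F1) the reduction of $J$ is generated by $p$-th powers. These have weight zero. By flatness and Nakayama's lemma, $J$ is generated by $r$ elements $f_i$ of weight zero. Their linear parts involve only variables of weight zero, which proves i).

Write $f_i=\sum c_{ij}y_j$ with $c_{ij}$ of weight $-\chi_j$. The socle of $A/\pi$ is generated by $\det(c_{ij})$ (see [dSRS97, §2]). This proves iii). ∎

**Proposition 5.2.3.** *Suppose that $G_k$ has no central $\mu_p$. Let $t$ be the largest integer such that $G_k$ contains $\mu_{p^t}$. Suppose that $t\geq1$ and that $G$ contains a subgroup $T\simeq\mu_{p^t}$. Then*
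$$m+r-2\leq e(n-t).\tag{3}$$
*Moreover, either $G_k=U\rtimes T_k$ with $U$ unipotent, or*
$$2m+r-3\leq e(n-t).\tag{4}$$

**Proof.** Put $X=G/T$, which has rank $p^{n-t}$. Since $T$ is the fibre of $G\to X$ at the origin, there is an exact sequence
$$\omega_X\to\omega_G\to\omega_T\to0.$$
So $\omega_X$ has at least $r-1$ cyclic summands.

Let $\rho$ be the number of nonzero weights of $\mu_p\subset T$ on $\omega_G\otimes k$, counted with multiplicity. By Lemma 5.2.2 ii), $\rho\geq1$. As $\omega_T$ has weight zero, Lemma 5.2.2 i) shows that $\omega_X$ has free rank at least $\rho$. Proposition 2.3.2 now gives (3). It gives (4) if that free rank is at least $2$.

Suppose then that $\omega_X$ has free rank $1$, so that $\rho=1$. By Lemma 5.2.2 iii), $\Delta$ is injective on $\mu_p$, hence on $T$. So $\delta$ maps to a generator of $\omega_T$, and $\omega_X\to\omega'_G$ is surjective. Thus $\omega'_G$ has free rank at most $1$.

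We claim that $U=\ker\Delta_k$ is unipotent. Otherwise it contains a copy of $\mu_p$, which lifts to a twist $G'$. Its weights are not all zero and have sum zero, so at least two are nonzero. The element $\delta$ has weight zero, because $\Delta$ is invariant under conjugation. By Lemma 5.2.2 i), $\omega'_{G'}$ has free rank at least $2$, a contradiction.

Finally, $G_k/U\subset\mathbb G_m$ is some $\mu_{p^{t'}}$, into which $T_k$ injects. The extension splits by (F3), so $t'=t$ by maximality. Hence $G_k=U\rtimes T_k$. ∎

### 5.3. End of the proof

We prove Theorem 1.0.1 for connected $G$ by induction on $n$. The case $n=0$ is trivial, and by Lemma 5.1.1 we may assume $r\geq2$.

If $G_k$ has a central $\mu_p$, then after a twist so does $G$, by Lemmas 5.2.1 and 5.2.2. The induction hypothesis applied to $G/\mu_p$ concludes. So we assume that there is no such subgroup.

Let $t\geq0$ be the largest integer such that $G_k$ contains $\mu_{p^t}$. After a twist, $G$ contains $\mu_{p^t}$ too. Let $g\in G(A)$ be the universal point. We must show that $g^{p^n}=1$.

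*First case: $t\geq1$ and (4) holds.* Take $b$ as in Lemma 4.3.1, so that $g^{p^b}$ lies in $G_k[F^{h_2}]$ modulo $\pi$. Put $l=n-b-h_2$. Since $n\geq h_1+h_2+r-2$, we have
$$2l\geq2n-h_1-h_2-t\geq(n-t)+(r-2).$$
With (4), this gives $2el\geq2m+2r-5$. The left side is even, so $el\geq m+r-2$. Lemma 2.2.1 ii), applied to $g^{p^b}$ with $j=h_2$, gives $g^{p^n}=1$.

In the remaining cases $G_k=U\rtimes\mu_{p^t}$ with $U$ unipotent. This follows from (F2) if $t=0$, and from Proposition 5.2.3 otherwise. Note that $h_1\geq t$.

*Second case: $h_1=t$.* Then $t\geq1$ and $G_k=G_k[F^t]$. By (3), Lemma 2.2.1 ii) applies with $j=t$ and $l=n-t$.

*Third case: $t\geq1$ and $r=2$.* Lemma 4.2.2 applies, since $\mu_p$ is not central. Put $q=p^t$ and let $y\in A$ lift $\lambda-1$. Then $y^q\in\pi A$ and $\mathfrak a(g^q)\subset(y^{q-1},\pi)$.

For $1\leq i\leq p$ we have $i(q-1)\geq(i-1)q$, so $y^{i(q-1)}\in\pi^{i-1}A$. Hence $\mathfrak a(g^q)^p\subset\pi^{p-1}A$, and (1) gives $g^{pq}\equiv1\pmod{\pi^e}$. By Lemma 2.2.1 i) with $l=n-t-1$, we get $g^{p^n}\equiv1\pmod{\pi^{e(n-t)}}$. Since $m\leq e(n-t)$ by (3), $g^{p^n}=1$.

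*Last case: $h_1>t$ and $r(U)\geq2$.* This is all that remains. If $p$ is odd, $G_k$ is killed by $p^{\lfloor n/2\rfloor}$ by Lemma 4.2.1, and Theorem 1.0.2 concludes.

Suppose $p=2$, so that $e=1$. By Lemma 4.2.1, $G_k$ is killed by $p^b$ with $b=\lceil n/2\rceil$.

If $\omega_G$ has positive free rank, Theorem 1.0.2 gives $m\leq b$. By Lemma 2.2.1 i), $G$ is killed by $p^{b+m-1}$, and $b+m-1\leq2b-1\leq n$.

If $\omega_G$ has free rank zero, then $t=0$ by Lemma 5.2.2. Corollary 3.3.2 shows that $G_k$ is killed by $p^{\lfloor n/2\rfloor}$, and Theorem 1.0.2 concludes again. ∎

## 6. Consequences

### 6.1. Other bases

**Theorem 6.1.1.** *Let $R'$ be an Artin local ring of residue characteristic $p$. Suppose that its maximal ideal $\mathfrak m$ is principal and that $\mathfrak m^{p-1}\subset pR'$. Then every group over $R'$ is killed by its order.*

**Proof.** We have $pR'=\mathfrak m^e$ for some $1\leq e\leq p-1$. By Cohen's theorem, $R'$ is a quotient of $W[[x]]$, where $W$ is a Cohen ring and $x$ maps to a generator of $\mathfrak m$. So for some unit $u$ it is a quotient of $\mathcal O'=W[[x]]/(p-ux^e)$. This is a discrete valuation ring with ramification index $e$.

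By [EGA, $0_{\mathrm{III}}$, 10.3.1], $\mathcal O'$ embeds in a complete discrete valuation ring with the same uniformizer and with algebraically closed residue field. The assertion can be checked after this faithfully flat extension, where it is Theorem 1.0.1. ∎

**Corollary 6.1.2.** *Let $K$ be a number field and $\mathfrak c$ a nonzero ideal of $\mathcal O_K$. Suppose that each prime dividing $\mathfrak c$ has ramification index smaller than its residue characteristic. Let $B$ be a flat $\mathcal O_K/\mathfrak c$-algebra with reduced fibres. Then every group over $B$ is killed by its order.*

**Proof.** We may assume that $\mathfrak c=\mathfrak p^m$. Let $\pi$ generate $\mathfrak p/\mathfrak p^m$. For each minimal prime $\mathfrak q$ of $B$, the maximal ideal of $B_{\mathfrak q}$ is generated by $\pi$, so Theorem 6.1.1 applies to $B_{\mathfrak q}$.

It remains to see that $B\to\prod B_{\mathfrak q}$ is injective. A nonzero element of $B$ has the form $\pi^iz$ with $i<m$ and $z\notin\pi B$. Since $B/\pi$ is reduced, $z$ is a unit in some $B_{\mathfrak q}$. By flatness, $\pi^i\neq0$ there. ∎

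The case $K=\mathbb Q$ gives Theorem 1.0.4.

### 6.2. Two examples

Let $p$ be odd, $\mathcal O=W(k)$ and $b\geq1$. Let $E$ be a supersingular elliptic curve over $k$. By Serre–Tate and Grothendieck–Messing theory [Mes72], a homomorphism of elliptic curves over $k$ extends to given lifts over $W_m(k)$ if and only if it respects their Hodge lines in crystalline cohomology.

Take two lifts $E_1,E_2$ of $E$ to $W_{b+1}(k)$ whose Hodge lines differ modulo $p^2$. Multiplication by $p^j$ extends to a map between them, in either direction, exactly when $j\geq b$. Let $G$ be the kernel of the isogeny $E_1\to E_2$ lifting $p^b$. Its special fibre $E[p^b]$ is killed by $p^b$. But $G$ is killed by $p^{b+j}$ only if $p^j$ lifts to a map $E_2\to E_1$. So the exponent of $G$ is $p^{2b}$, which is also its order. The bound of Theorem 1.0.2 is attained.

Next, the isogeny $p^{b-1}F:E\to E^{(p)}$ extends to any lifts over $W_b(k)$. Its kernel $\Gamma$ therefore lifts to $W_b(k)$. It is connected and unipotent, of order $p^{2b-1}$ and exponent $p^b$. If it lifted to $W_{b+1}(k)$, Theorem 1.0.2 and Corollary 3.3.2 would show that it is killed by $p^{b-1}$, which is false. So $eb+1$ cannot be replaced by $eb$ in Theorem 1.0.3.
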